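# Large deviations and transitions between steady flows for the three-dimensional Landau–Lifshitz–Navier–Stokes equations in the inviscid limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the incompressible Navier–Stokes equations with thermal noise on the three-dimensional torus, when the temperature and the viscosity vanish together. We prove a full large deviations principle by the weak convergence method. The rate function is finite only on subsolutions of the Euler equations. Apart from the cost of the initial state, it equals the total increase of the kinetic energy. This is the Jensen–Varadhan principle for the Euler equations, and its lower bound needs no regularity. The main ingredient is a family of swirling jets which store, carry and exchange energy with arbitrarily small loss. As applications, we compute the cost of transitions between steady flows, and we characterise the weak solutions with non-increasing energy as the inviscid limits under forces of size $o(\sqrt\nu)$ in $L^2H^{-1}$.

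**Contents.** 1. Introduction. 2. Preliminaries. 3. The existence of approximate solutions. 4. The transport of energy in a pipe. 5. The exchange of energy between pipes. 6. The Large Deviations Principle. 7. Application to weak solutions and to steady flows. Appendix A. The variational representation.

## 1. Introduction

Thermal noise was introduced into the equations of fluid mechanics by Landau and Lifshitz [17]. To write their model, let $\mathbb H$ be the space of divergence-free $L^2$ fields with zero mean on $\mathbb T^3=\mathbb R^3/\mathbb Z^3$. Let $\Pi_\Lambda$ be the orthogonal projection onto the modes of $\mathbb H$ with frequency at most $\Lambda$. We consider

$$
\begin{cases}du^\varepsilon=\big[\nu\Delta u^\varepsilon-\Pi_\Lambda\operatorname{div}(u^\varepsilon\otimes u^\varepsilon)\big]dt+\sqrt{2\nu\varepsilon}\,(-\Delta)^{1/2}d\mathcal B,\\ u^\varepsilon(0)=\Pi_\Lambda u_0+\sqrt\varepsilon\,\mathcal G.\end{cases}\tag{1.1}
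$$

Here $u_0\in\mathbb H$ is arbitrary, $\mathcal B$ is a standard Wiener process in $\Pi_\Lambda\mathbb H$, and $\mathcal G$ is an independent standard Gaussian vector in that space. Thus $\varepsilon$ is the temperature, and the fluid starts with equilibrium fluctuations around $u_0$. We assume that, as $\varepsilon\to0$,

$$
\nu\to0,\qquad \nu^{3/4}\Lambda\to\infty,\qquad \varepsilon\Lambda^3(\nu^{-1}+\nu\Lambda^2)\to0.\tag{1.2}
$$

The second condition says that the Kolmogorov scale is resolved. One may take $\Lambda=\nu^{-1}$ and $\varepsilon=o(\nu^4)$. The formal limit of (1.1) is the Euler system

$$
\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad\operatorname{div}u=0.\tag{1.3}
$$

Its weak solutions are not unique, even when their energy does not increase [11, 24]. Bandak, Mailybaev, Eyink and Goldenfeld [2] argue that thermal noise triggers this non-uniqueness at high Reynolds number. This raises the question of which weak solutions the noise can produce, and with what probability.

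For the exclusion process, Jensen [16] and Varadhan [25] proposed that the cost of a weak solution is the positive part of its entropy production. Quastel and Tsai [22] obtained a full principle for the totally asymmetric process, with a relaxation of this cost. For scalar viscous laws, Bellettini, Bertini, Mariani and Novaga [3] and Mariani [19] proved one bound in general and the other for special solutions. Mariani singles out systems as a much harder problem.

For three-dimensional fluids the closest results are those of Quastel and Yau [23] and of Gess, Heydecker and Wu [14]. They concern fixed viscosity, and their lower bounds hold on restricted classes of paths. Bessaih and Millet [4] treat a two-dimensional inviscid limit with regular noise and a well-posed limit equation. We know of no earlier large deviations principle of Jensen–Varadhan type for (1.3).

We prove such a principle here. We take the plan from Brzeźniak, Goldys and Jegaraj [7]. For the Landau–Lifshitz–Gilbert equation they combine the variational representation [5, 9] with compactness of the controlled solutions, and they turn explicit controls into lower bounds for transitions. Their solution map is weak-to-strong continuous. In our limit this continuity fails, so we recover compactness by adding the momentum flux $u\otimes u$ to the state. Most of the work then lies in constructing the controls.

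The paper is organised as follows.

Section 2 defines the rate function. In Section 3 we build approximate solutions from swirling jets of width $\sqrt\nu$. Weak waves at the Kolmogorov scale supply, at negligible cost, the shear stresses that do no work.

In Section 4 we move energy across and along each jet, and in Section 5 between different jets. After this only the increase of the total energy has to be paid for.

The main result, Theorem 6.1, is proved in Section 6. Section 7 contains the applications. Our results do not settle the fixed-viscosity problem of [14] or the unforced inviscid limit.

Several devices are borrowed:

- the two-scale ansatz in Lagrangian labels, from McLaughlin, Papanicolaou and Pironneau [20];
- disjoint jets, from Daneri and Székelyhidi [10];
- the use of third moments to prescribe an energy flux, from Isett [15];
- sheared waves and their geometric optics, from Orr [21] and Lifschitz and Hameiri [18];
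- fast oscillations which generate a Lie bracket, from geometric control theory, see for example [1].

### 1.1. Notations

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the product of $L^2$, and $\mathcal P$ for the projection onto $\mathbb H$. We put $a\odot b=a\otimes b+b\otimes a$. On any flat torus,

$$
\|f\|_*=\sup\{(f,\phi):\ \operatorname{div}\phi=0,\ \textstyle\int\phi=0,\ \|\nabla\phi\|\le1\}.
$$

Gradients have norm zero, and $\|\operatorname{div}S\|_*\le\|S\|$. The completion of $\mathbb H$ in this norm is $\mathbb H^{-1}$. We denote by $\mathcal R$ a Fourier multiplier of order $-1$ with symmetric values such that $\operatorname{div}\mathcal Rf=f-\int f$, see [12]. The sign $\iint$ means integration over $[0,T]\times\mathbb T^3$.

## 2. Preliminaries

Let $\mathcal M$ be the space of finite measures on $[0,T]\times\mathbb T^3$ with values in the non-negative symmetric matrices, with the weak topology. Our state space is the Polish space

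$$
\mathcal X_T=C([0,T];\mathbb H^{-1})\times\mathcal M.
$$

A pair $(u,Q)\in\mathcal X_T$ is a *subsolution* if $u\in L^2(0,T;\mathbb H)$ and

$$
\partial_tu+\mathcal P\operatorname{div}Q=0,\qquad R:=Q-u\otimes u\ge0.
$$

Weak solutions of (1.3) correspond to $R=0$. Put

$$
\mathcal V(Q)=\sup\Big\{-\tfrac12\int\varphi'(t)\,d\operatorname{tr}Q:\ \varphi\in C^1([0,T]),\ 0\le\varphi\le1,\ \varphi(T)=0\Big\}.
$$

If $\mathcal V(Q)<\infty$, the time marginal of $\frac12\operatorname{tr}Q$ has a density $E\le\mathcal V(Q)$, called the *energy*. It has bounded variation, and

$$
\mathcal V(Q)=E(0+)+(dE)^+\big((0,T)\big).
$$

For a subsolution we then have $\|u(t)\|^2\le2\mathcal V(Q)$ for every $t$. The rate function is

$$
I(u,Q)=\mathcal V(Q)-(u(0),u_0)+\tfrac12\|u_0\|^2\tag{2.1}
$$

on subsolutions with $\mathcal V(Q)<\infty$, and $I=\infty$ elsewhere. When it is finite,

$$
I(u,Q)=\tfrac12\|u(0)-u_0\|^2+\big(E(0+)-\tfrac12\|u(0)\|^2\big)+(dE)^+\big((0,T)\big).
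$$

A subsolution is *strict* if $u$ and $R$ are smooth on $[0,T]\times\mathbb T^3$ and $R>0$. We then also denote it by $(u,R)$.

**Lemma 2.1.** *The function $I$ has compact level sets. If $I(Z)<\infty$, there are strict subsolutions $Z_n\to Z$ with $I(Z_n)\to I(Z)$. If the energy of $Z$ is non-increasing, so is that of $Z_n$.*

*Proof.* We have

$$
I\ge\tfrac12\big(\sqrt{2\mathcal V(Q)}-\|u_0\|\big)^2.\tag{2.2}
$$

Hence on a level set $E$ is bounded, and $u$ is bounded in $\mathbb H$ and Lipschitz in $H^{-4}$. This gives relative compactness. The constraint $Q\ge u\otimes u$ is convex, so it survives weak limits, and $\mathcal V$ is lower semicontinuous. Thus the level sets are closed.

For the approximation, pass to $(\lambda u(\lambda t),\lambda^2Q(\lambda t))$ with $\lambda<1$. Mollify in $x$, and average smoothly over small forward time shifts. These operations preserve subsolutions and monotonicity of the energy, and they do not increase $\mathcal V$. Finally add a small multiple of the identity to $Q$. ∎

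**Lemma 2.2** (Nash's decomposition, cf. [10]). *Let $\mathcal K$ be a compact set of positive definite matrices. If the directions of $\zeta_1,\dots,\zeta_n\in\mathbb R^3$ are sufficiently dense, there are smooth positive functions $c_i$ near $\mathcal K$ with $C=\sum c_i(C)\,\zeta_i\otimes\zeta_i$.*

*Proof.* The set $\mathcal K$ lies in the interior of the cone generated by the $\zeta_i\otimes\zeta_i$. Positive affine solutions therefore exist locally, and a partition of unity joins them. ∎

For a smooth $\mathbb H$-valued field $v$ put

$$
\mathcal N_\nu(v)=\partial_tv+\operatorname{div}(v\otimes v)-\nu\Delta v,\qquad\mathcal A_\nu(v)=\frac1{4\nu}\int_0^T\|\mathcal N_\nu(v)\|_*^2\,dt.
$$

**Definition 2.3.** A family of smooth $\mathbb H$-valued fields $v^\nu$ *realises* a strict subsolution $(u,R)$ if, as $\nu\to0$:

1. $v^\nu$ is bounded in $L^\infty$ and converges to $u$ in $C([0,T];\mathbb H^{-1})$;
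2. $v^\nu\otimes v^\nu\rightharpoonup u\otimes u+R$ at every time;
3. $\|v^\nu-\Pi_\Lambda v^\nu\|_{L^\infty}=o(\sqrt\nu)$ whenever $\nu^{3/4}\Lambda\to\infty$.

We denote by $\mathcal C(u,R)$ the infimum of $\limsup\mathcal A_\nu(v^\nu)$ over such families.

Fix a strict subsolution and put $D_t=\partial_t+u\cdot\nabla_x$. A *label map* is a smooth family $\Phi(t,\cdot)$ of volume-preserving diffeomorphisms of $\mathbb T^3$, with $\Phi-x$ periodic and $D_t\Phi=0$. The inverse flow of $u$ is an example. Put $F=(\nabla\Phi)^{-1}$. For constant $\zeta$, the field $B=F\zeta$ is divergence-free and $D_tB=(B\cdot\nabla)u$.

A *profile* is a smooth function $g(t,x,s,y)$, with $y\in\mathbb T^3$, which is periodic in $s$. Its means in $y$ and in $s$ are denoted by $\langle g\rangle$ and $\overline g$. The *cell* at $(t,x)$ is the flat torus $\mathbb R^3/F\mathbb Z^3$, with coordinate $Y=Fy$. Derivatives in $t$ and $x$ are always taken at fixed $s$ and $y$. For an integer $k$ put $[g]=g(t,x,kt,k\Phi(t,x))$. Then

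$$
\nabla[g]=[\nabla_xg+k\nabla_Yg],\qquad D_t[g]=[D_tg+k\partial_sg].
$$

For a profile, $\|g\|_*$ is the norm in the cell.

**Lemma 2.4.** *If $\langle g\rangle=0$, then $\|[g]\|_{H^{-1}}\le C/k$, where $C$ depends on finitely many derivatives of $g$. Moreover,*

$$
\limsup_{k\to\infty}k^2\int_0^T\|[g]\|_*^2\,dt\le\iint\overline{\|g\|_*^2}.
$$

*Proof.* The Stokes problem in the cell gives $g=\operatorname{div}_YS+\nabla_Yp$, with $\langle S\rangle=0$, $\langle p\rangle=0$ and $\langle|S|^2\rangle=\|g\|_*^2$. Then

$$
k[g]=\operatorname{div}[S]+\nabla[p]-[\operatorname{div}_xS+\nabla_xp].
$$

This proves the first claim. By that claim the last term tends to zero in $H^{-1}$, and $\iint|[S]|^2\to\iint\overline{\langle|S|^2\rangle}$. ∎

## 3. The existence of approximate solutions

Fix a strict subsolution $(u,R)$ and a label map. Choose finitely many disjoint closed geodesics $y_i+\mathbb R\zeta_i$, with $\zeta_i\in\mathbb Z^3$ primitive. In the cell they have lengths $L_i=|F\zeta_i|$. Choose $r_0$ so small that the tubes of radius $2r_0$ around them are embedded and disjoint for all $(t,x)$.

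The closed tubes of radius $r_0$ are the *pipes*. Their complement, the *exterior*, is connected. In each pipe we use cylindrical coordinates $(r,\vartheta,z)$. In Sections 3 and 4 a prime denotes $\partial_r$.

Let $U_i=(\Omega_i,w_i)$ be smooth functions of $(t,x,r)$ which vanish to infinite order at $r=0$ and $r=r_0$. Put

$$
W_i=r\Omega_ie_\vartheta+w_ie_z,\qquad P_i=-\int_r^{r_0}\rho\,\Omega_i^2\,d\rho
$$

in the $i$-th pipe, and extend these by zero. Put also

$$
\mathbf g_i=(r\Omega_i',w_i'),\qquad\tilde{\mathbf g}_i=\mathbf g_i+(2\Omega_i,0),\qquad M=\operatorname{diag}(r^3,r).
$$

We call $W=\sum W_i$ a *pipe system* for $(u,R)$ if:

- **(P1)** $\int_0^{r_0}w_i\,r\,dr=0$;
- **(P2)** $\Omega_i>0$ and $\mathbf g_i\cdot\tilde{\mathbf g}_i>0$ for $0<r<r_0$;
- **(P3)** at every $(t,x)$ the matrices $R_i=\langle W_i\otimes W_i\rangle$ span the symmetric matrices, and $\sum R_i=R$.

With $P=\sum P_i$ we have $\operatorname{div}_Y(W\otimes W)+\nabla_YP=0$.

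By (P1), each $W_i$ has a vector potential supported in its pipe and independent of $z$. Let $A$ be the sum of these potentials minus its mean, and let $W^c=\operatorname{curl}_xA$. Then $W=\operatorname{curl}_YA$ and $\operatorname{div}_YW^c=-\operatorname{div}_xW$.

For $\kappa>0$ define the *residual* $\mathcal F=\mathcal F^0-\langle\mathcal F^0\rangle$, where

$$
\mathcal F^0=D_tW+(W\cdot\nabla_x)u+\operatorname{div}_x(W\otimes W)+\nabla_xP+\operatorname{div}_Y(W\odot W^c)-\kappa\Delta_YW.\tag{3.1}
$$

It is independent of $z$ in each pipe. In the $i$-th pipe define $\sigma_i(t,x,r)\in\mathbb R^2$ by

$$
\sigma_i'=\frac1{2\pi}\int_0^{2\pi}\big(r^2\mathcal F_\vartheta,\ r\mathcal F_z\big)\,d\vartheta,\qquad\sigma_i|_{r=0}=0.
$$

Finally put

$$
\mathcal J(t,x)=\sum_i2\pi L_i\int_0^{r_0}\frac{(\sigma_i\cdot U_i')^2}{U_i'\cdot MU_i'}\,dr.\tag{3.2}
$$

The integrand is at most $\sigma_i\cdot M^{-1}\sigma_i$, which is bounded. Hence $\mathcal J$ is continuous. The following theorem is the main result of this section.

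**Theorem 3.1.** *For every pipe system for $(u,R)$ and every $\kappa>0$,*

$$
\mathcal C(u,R)\le\frac1{4\kappa}\iint\mathcal J.
$$

We need two lemmas. For fixed $(t,x)$, let $\mathscr S$ be the span of the following tensors in the cell:

- **(a)** smooth symmetric tensors with compact support in the exterior;
- **(b)** $W\odot V$, where $V$ is smooth, divergence-free, of zero mean, independent of $z$, and compactly supported in the part $0<r<r_0$ of a pipe;
- **(c)** $e_r\odot\tau$ in the $i$-th pipe, where $\tau=\tau_\vartheta e_\vartheta+\tau_ze_z$ and $(\tau_\vartheta,\tau_z)=\beta(r)\mathbf g_i^\perp$, with $\beta\in C_c^\infty(0,r_0)$.

**Lemma 3.2.** $\inf_{S\in\mathscr S}\|\mathcal F+\operatorname{div}_YS\|_*^2\le\mathcal J$.

*Proof.* By duality it suffices to prove $|\langle\mathcal F\cdot\phi\rangle|^2\le\mathcal J\langle|\nabla_Y\phi|^2\rangle$ for divergence-free $\phi\in H^1$ whose gradient is orthogonal to $\mathscr S$.

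By (a), $\nabla_Y\phi$ is a constant antisymmetric matrix in the exterior. The exterior contains closed geodesics in two independent directions, so this matrix vanishes. Since $\langle\mathcal F\rangle=0$, we may assume that $\phi=0$ there.

In each pipe we replace $\phi$ by its average in $z$. This preserves the pairing with $\mathcal F$ and the orthogonality, and it does not increase the norm.

Taking $V=V_ze_z$ in (b) gives $\Omega\,\partial_\vartheta\phi_z=0$. Hence $\phi_z$ is radial.

Now consider an angular mode $j\ne0$. By incompressibility its planar components are $\phi_r=-ijf(r)$ and $\phi_\vartheta=(rf)'$, where $\int(|f|^2+|f'|^2)\,r\,dr<\infty$ and $f(r_0)=0$. Its symmetric gradient $\mathsf e$ satisfies

$$
\mathsf e_{\vartheta\vartheta}=ijf',\qquad2\mathsf e_{r\vartheta}=rf''+f'+(j^2-1)f/r.
$$

Planar fields $V$ in (b) show that $r\Omega(\mathsf e_{r\vartheta},\mathsf e_{\vartheta\vartheta})e^{ij\vartheta}$ is curl-free. This is the equation

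$$
(r^3\Omega^2f')'=(j^2-1)\,r\Omega^2f.
$$

Test it with $\chi^2\bar f$, where $\chi$ cuts off the two endpoints. The error $\int r^3\Omega^2\chi'^2|f|^2$ tends to zero, because $r^3\Omega^2\le Cr\operatorname{dist}(r,\{0,r_0\})^2$. We obtain $f'=0$, and so $f=0$.

Thus $\phi=r\tilde\Omega e_\vartheta+\tilde we_z$ in each pipe, with $\tilde U=(\tilde\Omega,\tilde w)$ depending only on $r$. Using $\langle|\nabla_Y\phi|^2\rangle=2\langle|\mathsf e|^2\rangle$, we get

$$
\langle\mathcal F\cdot\phi\rangle=-\sum_i2\pi L_i\int\sigma_i\cdot\tilde U_i'\,dr,\qquad\langle|\nabla_Y\phi|^2\rangle=\sum_i2\pi L_i\int\tilde U_i'\cdot M\tilde U_i'\,dr.
$$

By (c), $\tilde U_i'$ is parallel to $U_i'$ almost everywhere. The Cauchy–Schwarz inequality ends the proof. ∎

The next lemma produces the stresses (c). Fix a pipe. For $(j,l)\in\mathbb Z^2\setminus\{0\}$ put $\mathbf h=(j/r,2\pi l/L)$ and

$$
\Theta=j\vartheta+\frac{2\pi l}Lz-s\Big(j\Omega+\frac{2\pi l}Lw\Big),\qquad\xi=\nabla_Y\Theta=(-s\,\mathbf h\cdot\mathbf g,\ \mathbf h).
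$$

Vectors are written in the frame $(e_r,e_\vartheta,e_z)$. We have $\partial_s\Theta+W\cdot\xi=0$.

For an axisymmetric field $a=(a_r,a_\vartheta,a_z)$ independent of $z$, put $\tau_a=a_r(a_\vartheta,a_z)$ and

$$
\mathcal La=\partial_sa+(W\cdot\nabla_Y)a+(a\cdot\nabla_Y)W=\partial_sa+(-2\Omega a_\vartheta,\ a_r\tilde{\mathbf g}).
$$

Let $\pi_\xi$ be the orthogonal projection onto $\xi^\perp$.

**Lemma 3.3.** *Fix $(t,x,r)$ with $0<r<r_0$, a vector $\tau\perp\mathbf g$, and $\delta>0$. There are $(j,l)$, an integer $K$, a number $\varkappa>0$ and $a\in C_c^\infty((-K,K);\mathbb R^3)$ with $a\cdot\xi=0$, such that*

$$
|\overline{\tau_a}-\tau|<\delta,\qquad\overline{\left(\frac{\big|\pi_\xi\mathcal La+\varkappa|\xi|^2a\big|^2}{\varkappa|\xi|^2}\right)}<\delta^2.\tag{3.3}
$$

*The bars denote averages over $(-K,K)$.*

*Proof.* Let $\mathbf e=\mathbf h/|\mathbf h|$, $\mathbf d=\mathbf e^\perp$, $b=\mathbf e\cdot\mathbf g$ and $\gamma=\mathbf d\cdot\tilde{\mathbf g}$. The available directions $\mathbf e$ are dense. We let $\mathbf e\to\tilde{\mathbf g}/|\tilde{\mathbf g}|$, with $\gamma\neq0$ of a prescribed sign. Then $\gamma\to0$, and $b\to b_0>0$ by (P2).

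A vector orthogonal to $\xi$ can be written as

$$
a^0=\frac{p_1}{1+b^2s^2}\,(1,\ bs\,\mathbf e)+p_2\,(0,\mathbf d).
$$

Taking the products of $\mathcal La^0$ with $(1,bs\mathbf e)$ and $(0,\mathbf d)$ shows that $\pi_\xi\mathcal La^0=0$ is equivalent to

$$
\partial_sp_1=2\Omega\,\mathbf d_1p_2,\qquad\partial_sp_2=-\frac{\gamma p_1}{1+b^2s^2}.
$$

Take $K=\lceil|\gamma|^{-3/4}\rceil$ and solve with $(p_1,p_2)(-K)=(1,0)$. As long as $|p_1|\le2$, we have $|p_2|\le C|\gamma|$ and $|p_1-1|\le C|\gamma|K\to0$. So these bounds hold on $[-K,K]$, and $|a^0|^2\le C/(1+s^2)$ there.

Let $a=\chi(s/K)a^0$, where $\chi\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. By dominated convergence,

$$
\frac1\gamma\int\tau_a\cdot\mathbf d\,ds\to-\frac{\pi^2}{2b_0^2}.
$$

The identity $a^0\cdot\mathcal La^0=0$ reads $\frac12\partial_s|a^0|^2=-\tau_{a^0}\cdot\mathbf g$. Integration by parts therefore gives

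$$
\int\tau_a\cdot\mathbf g\,ds=O(K^{-2})=o(\gamma).
$$

The limit of $\mathbf d$ is not parallel to $\mathbf g$, since $b_0\ne0$. Hence $|\gamma|^{-1}\int\tau_a\,ds$ converges to a non-zero multiple of $\mathbf g^\perp$, whose sign we can choose.

Finally take $\varkappa=K^{-3}|\mathbf h|^{-2}$. The integral over $s$ of the second expression in (3.3) is at most

$$
C\int_{K/2<|s|<K}\frac{K^{-2}s^{-2}}{K^{-3}s^2}\,ds+C\int_{-K}^KK^{-3}\,ds\le CK^{-2}=o(\gamma).
$$

It remains to multiply $a$ by $(\lambda K/|\gamma|)^{1/2}$, with the appropriate fixed $\lambda\ge0$, and to take $\gamma$ small. ∎

*Proof of Theorem 3.1.* Fix $\delta>0$. All profiles below are chosen before $\nu$ tends to zero.

**Step 1.** Apply Lemma 3.2 at a point $(t,x)$, and extend a nearly optimal tensor smoothly to a neighbourhood. To do this, keep the part (a) fixed as a function of $y$, and keep $V$ and $\beta$ fixed in cylindrical coordinates. A partition of unity then gives profiles $S$, $V_0$ and $\tau$, of types (a), (b) and (c), with

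$$
\|\mathcal F+\operatorname{div}_Y(S+W\odot V_0+e_r\odot\tau)\|_*\le\mathcal J^{1/2}+\delta.\tag{3.4}
$$

**Step 2.** We find a profile $Z$, supported in the exterior, with $\operatorname{div}_YZ=0$, $\langle Z\rangle=0$ and

$$
\|\operatorname{div}_Y(Z\otimes Z-S)\|_*\le\delta.\tag{3.5}
$$

Let $\chi$ be supported in the exterior and equal to $1$ on the support of $S$. For large $\lambda$, Lemma 2.2 gives $S+\lambda\,\mathrm{Id}=\sum b_j^2\,F\eta_j\otimes F\eta_j$, with $\eta_j\in\mathbb Z^3$. Choose $\psi_j(y)$ with disjoint supports, such that $\eta_j\cdot\nabla\psi_j=0$, $\langle\psi_j\rangle=0$ and $\langle\psi_j^2\rangle=1$. Write $\psi_jF\eta_j=\operatorname{curl}_YA_j$ and put

$$
Z=n^{-1}\operatorname{curl}_Y\sum_j\chi b_jA_j(t,x,ny)=\sum_j\chi b_j\psi_j(ny)F\eta_j+O(1/n).
$$

Up to a gradient and the divergence of a tensor of size $O(1/n)$, the field in (3.5) equals

$$
\sum_j(\psi_j^2(ny)-1)\operatorname{div}_Y(\chi^2b_j^2\,F\eta_j\otimes F\eta_j).
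$$

This tends to zero in $H^{-1}$, uniformly in $(t,x)$. We fix a large integer $n$.

**Step 3.** Apply Lemma 3.3 at each point of the support of $\tau$. At nearby points $(t,x,r)$, keep $j,l,K,\varkappa$ and project $a$ onto the new plane $\xi^\perp$. The inequalities (3.3) persist in a neighbourhood.

Take a finite cover by such neighbourhoods. Multiply the amplitudes by cutoffs in $(t,x,r)$ with disjoint supports and values in $[0,1]$. Choose them so that their sum equals $1$ on the support of $\tau$, except on a set of small measure. Extend each pair $(a,\Theta)$ from $(-K,K)$ periodically in $s$.

We use one letter $a$ for the sum of these amplitudes. On each piece, $\Theta$, $\xi$ and $\varkappa$ are those of that piece. The second bound in (3.3) holds everywhere, and

$$
\iint\langle|\overline{\tau_a}-\tau|^2\rangle\le C\delta^2.\tag{3.6}
$$

**Step 4.** Since $a$ is axisymmetric, $\operatorname{div}_Y(a\otimes a-e_r\odot\tau_a)$ is radial, and hence a gradient. Define $V_1$ by

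$$
\partial_sV_1=-\operatorname{div}_Y\big(e_r\odot(\tau_a-\overline{\tau_a})\big),\qquad\overline{V_1}=0.
$$

It is axisymmetric and has no radial component, and $\langle V_1\rangle=0$. Put $V=V_0+V_1+\sum\lambda_i(t,x)W_i$. Then $\operatorname{div}_Y(W\odot(V-V_0))$ is again a radial gradient.

By (P3) we can choose smooth $\lambda_i$ so that

$$
\Sigma=\langle W\odot(W^c+V)+Z\otimes Z+a\otimes a\rangle
$$

has zero mean in $s$. Let $u_2(t,x,s)$ be the solution of $\partial_su_2=-\mathcal P\operatorname{div}_x\Sigma$ with zero mean in $s$. Let $A_Z$ and $A_V$ be vector potentials of $Z$ and $V$ with zero mean in the cell.

Take $k=\lfloor(\kappa/\nu)^{1/2}\rfloor$ and, on each piece, $N=\lfloor(\varkappa k/\kappa)^{1/2}\rfloor$. Then $\nu k^2\to\kappa$ and $\nu kN^2\to\varkappa$. Define $v^\nu=v_1+v_2$, where

$$
v_1=u+k^{-1}\operatorname{curl}\big[A+k^{-1/2}A_Z+k^{-1}A_V\big]+k^{-2}[u_2],
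$$

$$
v_2=\frac{\sqrt2}{k^{3/2}N}\operatorname{curl}\Big[\frac{a\times\xi}{|\xi|^2}\sin N\Theta\Big].
$$

Thus

$$
v_1=u+[W+k^{-1/2}Z+k^{-1}(W^c+V)+O(k^{-3/2})],
$$

$$
v_2=\operatorname{Re}\big[(\sqrt{2/k}\,a+O(k^{-1}))e^{iN\Theta}\big].
$$

Here and below, the $O$-terms inside brackets are profiles, estimated with all their derivatives.

**Step 5.** The expression $\mathcal N_\nu(v_1)+k^{-1}\operatorname{div}[a\otimes a]+\nabla[P]$ has the form $[g_k]$. The terms of order $k$ in $g_k$ cancel, because $W$ is steady in the cell. The terms of order $k^{1/2}$ vanish, because $W$ and $Z$ have disjoint supports. Therefore

$$
g_k-\langle g_k\rangle=\mathcal F+\partial_sV+\operatorname{div}_Y(W\odot V+Z\otimes Z+a\otimes a)+O(k^{-1/2}).
$$

By Step 4, the leading part equals $\mathcal F+\operatorname{div}_Y(W\odot V_0+Z\otimes Z+e_r\odot\overline{\tau_a})$, up to a gradient in $Y$. The mean is

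$$
\langle g_k\rangle=\partial_tu+\operatorname{div}(u\otimes u+R)+\nabla\langle P\rangle+k^{-1}(\partial_su_2+\operatorname{div}_x\Sigma)+O(k^{-3/2}).
$$

This is a gradient up to $O(k^{-3/2})$. By Lemma 2.4 and (3.4)–(3.6),

$$
\limsup_{\nu\to0}\Big(\frac1{4\nu}\int_0^T\|[g_k]\|_*^2\,dt\Big)^{1/2}\le\Big(\frac1{4\kappa}\iint\mathcal J\Big)^{1/2}+C\delta,\tag{3.7}
$$

where $C$ does not depend on $\delta$.

**Step 6.** We estimate the remaining terms of $\mathcal N_\nu(v^\nu)$. For a profile $f$ supported in one piece,

$$
[fe^{iN\Theta}]=\frac1{iNk}\operatorname{div}\Big[\frac{f\otimes\xi}{|\xi|^2}e^{iN\Theta}\Big]+[O(N^{-1})e^{iN\Theta}].
$$

Iteration shows that its norm $\|\cdot\|_*$ is $O((Nk)^{-1})$. If $f$ is parallel to $\xi$, the leading term can be replaced by a gradient. Hence

$$
\|[fe^{iN\Theta}]\|_*\le\frac1{Nk}\Big(\big\|[\,|\pi_\xi f|/|\xi|\,]\big\|+o(1)\Big).\tag{3.8}
$$

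We have $v_2\otimes v_2-k^{-1}[a\otimes a]=k^{-1}[a\otimes a\cos2N\Theta]+O(k^{-3/2})$ uniformly. Since $a\cdot\xi=0$, the divergence of the first term has the form $\operatorname{Re}[O(1)e^{2iN\Theta}]$. By (3.8), the quadratic remainder has norm $O(k^{-3/2})=o(\sqrt\nu)$.

On the support of $v_2$ we have $v_1=u+[W+O(k^{-1})]$. Using $\partial_s\Theta+W\cdot\xi=0$, we get

$$
\partial_tv_2+\operatorname{div}(v_1\odot v_2)-\nu\Delta v_2=\operatorname{Re}\Big[\big(\sqrt{2k}\,(\mathcal La+\varkappa|\xi|^2a)+O(1)\big)e^{iN\Theta}\Big].
$$

By (3.8), (3.3) and $\nu kN^2\to\varkappa$, its norm in $L^2(0,T;\|\cdot\|_*)$ is at most $(C\delta+o(1))\sqrt\nu$. Therefore (3.7) also bounds $\limsup\mathcal A_\nu(v^\nu)^{1/2}$.

Conditions 1 and 2 of Definition 2.3 follow from Lemma 2.4. For condition 3, consider a Fourier frequency $\omega$ with $|\omega|\ge Ck^{3/2}$, where $C$ is large. Each integration by parts in the Fourier coefficient of $v_1$ or $v_2$ gains a factor $k/|\omega|$. Since $k^{3/2}$ is of order $\nu^{-3/4}$, the tail beyond $\Lambda$ is smaller than any power of $\nu$. We conclude by letting $\delta\to0$. ∎

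## 4. The transport of energy in a pipe

A *decomposition* of a strict subsolution consists of a label map, vectors $\zeta_i\ne0$ such that the $\zeta_i\otimes\zeta_i$ span the symmetric matrices, and smooth functions $c_i>0$ with

$$
R=\sum_{i=1}^nc_i\,B_i\otimes B_i,\qquad B_i=F\zeta_i.
$$

The power needed by the $i$-th term is

$$
G_i=\tfrac12D_t(c_i|B_i|^2)+c_i\,B_i\otimes B_i:\nabla u=\tfrac12|B_i|^2D_tc_i+c_iD_t|B_i|^2.\tag{4.1}
$$

**Theorem 4.1.** *If all $\zeta_i$ are rational, then for any smooth functions $q_i(t,x)$,*

$$
\mathcal C(u,R)\le\sum_i\iint\big(G_i+\operatorname{div}(q_iB_i)\big)^+.
$$

We first remove the dependence on $r$ from Theorem 3.1. For a pipe system put

$$
H_i=\tfrac12D_t\operatorname{tr}R_i+R_i:\nabla u+\operatorname{div}_x\big\langle(\tfrac12|W_i|^2+P_i)W_i\big\rangle,
$$

$$
\mathcal D_i=\kappa\langle|\nabla_YW_i|^2\rangle=2\pi L_i\kappa\int U_i'\cdot MU_i'\,dr.
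$$

The quadratic terms in (3.1) equal $(W\cdot\nabla_x)W+(W^c\cdot\nabla_Y)W+(W\cdot\nabla_Y)W^c+\nabla_xP$. When multiplied by $W_i$ and averaged, the second gives $\langle\frac12|W_i|^2\operatorname{div}_xW_i\rangle$ and the third gives $\langle P_i\operatorname{div}_xW_i\rangle$. Hence

$$
-2\pi L_i\int\sigma_i\cdot U_i'\,dr=\langle\mathcal F\cdot W_i\rangle=H_i+\mathcal D_i.\tag{4.2}
$$

**Lemma 4.2.** *Suppose that the pipes come in groups of five, with the same $\zeta_i$ and $U_i$ within each group. Then*

$$
\mathcal C(u,R)\le\sum_i\iint\frac{(H_i+\mathcal D_i)^2}{4\mathcal D_i}.
$$

*Proof.* The pipes of one group are translates in $y$, so they have the same $\sigma_i$. We drop the index and put

$$
\omega=-\sigma\cdot U',\qquad m=U'\cdot MU',\qquad\omega^*=\kappa\frac{H+\mathcal D}{\mathcal D}\,m.
$$

Then

$$
\frac{2\pi L}{4\kappa}\int\frac{(\omega^*)^2}m\,dr=\frac{(H+\mathcal D)^2}{4\mathcal D}.
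$$

So it suffices to modify the system in such a way that $\omega$ becomes close to $\omega^*$ in $L^2(dr/m)$.

By (4.2), $\omega^*-\omega$ has zero integral. Cut it off near the endpoints and restore the integral with a small bump. This gives a smooth $\psi(t,x,r)$, compactly supported in $0<r<r_0$, such that $\omega+\psi'$ is as close to $\omega^*$ as we wish, uniformly in $(t,x)$.

Let $\mathbf n=(U')^\perp$, which does not vanish by (P2). Let $\chi\in C_c^\infty(0,r_0)$ equal $1$ on the support of $\psi$. Put

$$
\Gamma_1=\chi\,(\cos\theta+f\sin\theta)\,\mathbf n,\qquad f=\int_0^r\frac{2\psi}{\mathbf n\cdot M^{-1}\mathbf n}\,dr.
$$

The mean in $\theta$ of $\partial_\theta\Gamma_1\cdot M^{-1}\Gamma_1'$ is $-\psi$, and that of $\partial_\theta\Gamma_1'\cdot M^{-1}\Gamma_1'$ is zero. Therefore $-\partial_\theta\Gamma_1\cdot(M^{-1}\Gamma_1')'$ is the sum of $\psi'$ and a second harmonic in $\theta$. Choose a second harmonic $\Gamma_2$, parallel to $U'$, with

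$$
-\partial_\theta\Gamma_1\cdot(M^{-1}\Gamma_1')'-\partial_\theta\Gamma_2\cdot U'=\psi'.\tag{4.3}
$$

For small $\mu>0$, give the $j$-th pipe of the group the profile

$$
U^\mu=U+M^{-1}(\mu\Gamma_1+\mu^2\Gamma_2)',\qquad\theta=\frac t{\mu^2}+\frac{2\pi j}5.
$$

Conditions (P1) and (P2) persist.

The stress of one pipe is a trigonometric polynomial of degree four in $\theta$. Hence the stress of the group does not oscillate, and it differs from the original one by $O(\mu^2)$ in $C^\infty$. The stresses of the groups span the symmetric matrices. We can therefore restore (P3) by multiplying the profiles of each group by a common factor, equal to $1+O(\mu^2)$ in $C^\infty$.

The only time derivative of the profile in (3.1) occurs in $D_tW$, and it contributes $M\partial_tU$ to $\sigma'$. Consequently

$$
\sigma^\mu=\sigma+\mu^{-1}\partial_\theta\Gamma_1+\partial_\theta\Gamma_2+\big(O(\mu r^3),O(\mu r^2)\big).
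$$

Since $\partial_\theta\Gamma_1\cdot U'=0$, equation (4.3) gives

$$
-\sigma^\mu\cdot(U^\mu)'=\omega+\psi'+O(\mu\sqrt m).
$$

Also $(U^\mu)'\cdot M(U^\mu)'=(1+O(\mu))m$. Apply Theorem 3.1 for fixed $\mu$, and then let $\mu\to0$. ∎

*Proof of Theorem 4.1.* After rescaling $c_i$ and $q_i$, we may assume that the $\zeta_i$ are primitive integer vectors. Take five pipes for each $i$, and fix $\delta>0$. Let $\Omega_0=\exp(-1/(r(r_0-r)))$. Then $r\Omega_0'(r\Omega_0'+2\Omega_0)>0$ outside a compact interval $J\subset[r_0/2,r_0)$.

**Step 1.** Choose $w_0,w_+,w_-\in C_c^\infty(0,r_0)$ with disjoint supports and zero integrals against $r\,dr$, such that

$$
w_0'\ne0\text{ on }J,\qquad\int w_0^3\,r\,dr=0,\qquad\int w_\pm^3\,r\,dr=1.
$$

By concentrating $w_\pm$ we can make $\int w_\pm^2\,r\,dr$ arbitrarily small. With a constant $K>\sup|q_i|$, put

$$
w_i=\alpha_iw_0+\Big(K+\frac{q_i}{10\pi}\Big)^{1/3}w_+-\Big(K-\frac{q_i}{10\pi}\Big)^{1/3}w_-.
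$$

If $w_\pm$ are concentrated enough, the equation $\int w_i^2\,r\,dr=c_iL_i/(10\pi)$ determines a smooth $\alpha_i>0$.

Without swirl, each pipe has stress $\frac15c_iB_i\otimes B_i$, and its function $H$ equals $H_i^0=\frac15(G_i+\operatorname{div}(q_iB_i))$. Fix $\kappa$ so small that its dissipation $\mathcal D$ is less than $\delta$ everywhere.

**Step 2.** Fix a non-zero smooth $\chi\ge0$ supported in $J$, and put

$$
\Omega_i=\eta\,\Omega_0+\eta\,\beta_i(t,x)\,\chi(r)\big(2+\sin(r/\eta)\big),\qquad\beta_i>0.
$$

On $J$ we have $\mathbf g\cdot\tilde{\mathbf g}\ge w_i'^2-\Omega_i^2$. So (P2) holds for small $\eta$.

As $\eta\to0$, the function $\Omega_i$ and its derivatives in $(t,x)$ tend to zero uniformly, while

$$
\int r^3\Omega_i'^2\,dr\to\tfrac12\beta_i^2\int r^3\chi^2\,dr.
$$

Choose $\beta_i$ so that $\mathcal D_i\to((H_i^0)^2+\delta^2)^{1/2}$. Restore (P3) by factors which tend to $1$ in $C^\infty$, as in Lemma 4.2. Then $H_i\to H_i^0$.

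For $\mathcal D=(H^2+\delta^2)^{1/2}$ we have $(H+\mathcal D)^2/(4\mathcal D)\le H^++\delta$. Apply Lemma 4.2, let $\eta\to0$, and then let $\delta\to0$. ∎

## 5. The exchange of energy between pipes

We now come to the main deterministic result.

**Theorem 5.1.** *Let $(u,R)$ be a strict subsolution with energy $E$, and let $\delta>0$. There is a strict subsolution $(\hat u,\hat R)$, within $\delta$ of $(u,R)$ in the uniform norm, such that*

$$
\mathcal C(\hat u,\hat R)\le\int_0^T\dot E(t)^+\,dt+\delta.
$$

*Proof.* Apply Lemma 2.2 to $F^{-1}RF^{-T}$ to obtain a decomposition. Choose it so that each $\zeta_i$ has rationally independent coordinates, and so that no non-zero quartic form vanishes at all the $\zeta_i$.

Put $g_i(t)=\int G_i\,dx$. Since $\frac d{dt}\frac12\|u\|^2=\int R:\nabla u$, we have $\sum g_i=\dot E$. We will make every $g_i$ close to $\dot E/n$. Put

$$
\mathcal Z=\Big\{\gamma\in\mathbb R^n:\sum\gamma_i\,\zeta_i\otimes\zeta_i=0\Big\},\qquad\mathsf G(t)=\int F^TF\,dx.
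$$

**Step 1.** Fix $0\ne\ell\in2\pi\mathbb Z^3$, a vector $d\perp\ell$, a constant $K$, and a smooth $\gamma:[0,T]\to\mathcal Z$ with $|\gamma_i|<\min c_i$. For a large integer $m$ put $\phi=m(\ell\cdot\Phi-t)$, $B=Fd$, and

$$
\hat u=u+\frac KmB\sin\phi,\qquad\hat\Phi=\Phi-\frac K{m^2}\,d\cos\phi.
$$

Since $B\cdot\nabla\phi=0$, the field $\hat u$ is divergence-free and $\hat D_t\phi=-m$. Integration in the labels shows that $\hat u$ has zero mean. The map $\hat\Phi$ is a label map for $\hat u$, with $\hat F=F(\mathrm{Id}-\frac Km\sin\phi\;d\otimes\ell)$. Hence, with $b_i=2(\ell\cdot\zeta_i)\,B\cdot B_i$,

$$
|\hat B_i|^2=|B_i|^2-\frac Kmb_i\sin\phi+O(m^{-2}),\qquad\hat D_t|\hat B_i|^2=D_t|B_i|^2+Kb_i\cos\phi+O(m^{-1}).\tag{5.1}
$$

We have $\hat D_t\hat u-D_tu=-KB\cos\phi+O(1/m)$. Let $\xi=\nabla(\ell\cdot\Phi)$. Then $(\hat u,\hat R)$ is a subsolution with

$$
\hat R=R+\frac Km\,\frac{B\odot\xi}{|\xi|^2}\sin\phi+\frac1m\mathcal R\Big(f_1\sin\phi+\frac1mf_2\sin^2\phi\Big),
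$$

for suitable smooth $f_1,f_2$ independent of $m$. The last term is *negligible*: it tends to zero uniformly, and its first derivatives in $(t,x)$ tend to zero in $L^\infty(0,T;L^2)$.

Apply a fixed linear right inverse of $c\mapsto\sum c_i\zeta_i\otimes\zeta_i$ to $\hat F^{-1}\hat R\hat F^{-T}-F^{-1}RF^{-T}$. Since $\gamma\in\mathcal Z$, we may also add $\gamma\cos\phi$. We obtain a decomposition of $(\hat u,\hat R)$ with

$$
\hat c_i=c_i+\gamma_i\cos\phi+m^{-1}\tilde c_i\sin\phi+\text{negligible terms},
$$

where $\tilde c_i$ is smooth and independent of $m$. These coefficients are positive for large $m$, and

$$
\hat D_t\hat c_i=D_tc_i+m\gamma_i\sin\phi+(\dot\gamma_i-\tilde c_i)\cos\phi+o(1)\quad\text{in }L^\infty(0,T;L^2).
$$

Insert this and (5.1) in (4.1), and integrate in $x$. The integral of a fixed smooth function against a non-zero harmonic of $\phi$ is smaller than any power of $1/m$. The remaining new terms are $K\gamma_ib_i(\cos^2\phi-\frac12\sin^2\phi)$. Therefore, uniformly in $t$,

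$$
\hat g_i\to g_i+\frac K4\gamma_i\int b_i\,dx=g_i+\frac K2\gamma_i\;\zeta_i\cdot\mathsf G\,(d\otimes\ell)\zeta_i.\tag{5.2}
$$

**Step 2.** For a traceless matrix $\mathsf N$ put $p_{\mathsf N}(\zeta)=\zeta\cdot\mathsf G\mathsf N\zeta$. We claim that, for each $t$, the vectors $(\gamma_i\,p_{\mathsf N}(\zeta_i))_i$ with $\gamma\in\mathcal Z$ span the hyperplane of vectors with zero sum.

They lie in that hyperplane by the definition of $\mathcal Z$. Suppose that $\lambda\in\mathbb R^n$ is orthogonal to all of them. Then for every $\mathsf N$ there is a quadratic form $\tilde p_{\mathsf N}$ with $\lambda_ip_{\mathsf N}(\zeta_i)=\tilde p_{\mathsf N}(\zeta_i)$ for all $i$.

Choose $\mathsf N$ so that $p_{\mathsf N}$ is non-degenerate, hence irreducible, and vanishes at no $\zeta_i$. Choose $\mathsf N'$ with $p_{\mathsf N'}$ not proportional to $p_{\mathsf N}$. The quartic form $\tilde p_{\mathsf N}p_{\mathsf N'}-\tilde p_{\mathsf N'}p_{\mathsf N}$ vanishes at every $\zeta_i$, so it is zero. Hence $p_{\mathsf N}$ divides $\tilde p_{\mathsf N}$, and all the $\lambda_i$ are equal. This proves the claim.

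The traceless matrices have a basis $\mathsf N_1,\dots,\mathsf N_8$ of the form $d\otimes\ell$ used in Step 1. By the claim there are smooth $\gamma^{(j)}:[0,T]\to\mathcal Z$ with

$$
g_i+\frac12\sum_{j=1}^8\gamma_i^{(j)}p_{\mathsf N_j}(\zeta_i)=\frac{\dot E}n.
$$

Take $K$ so large that $\sum_j|\gamma_i^{(j)}|/K<\min c_i$. Apply Step 1 eight times in succession, with $\gamma=\gamma^{(j)}/K$, choosing each frequency after the previous one. Each application changes $u$, $R$ and $\mathsf G$ arbitrarily little in the uniform norm. By (5.2), we obtain a decomposed strict subsolution $(\hat u,\hat R)$ for which every $\hat g_i$ is uniformly as close to $\dot E/n$ as we wish.

**Step 3.** If $q_i=\varphi_i(t,\hat\Phi)$, then $\operatorname{div}(q_i\hat B_i)=(\zeta_i\cdot\nabla\varphi_i)(t,\hat\Phi)$. The coordinates of $\zeta_i$ are rationally independent, so every trigonometric polynomial with zero mean is of the form $\zeta_i\cdot\nabla\varphi_i$. We can therefore choose smooth $q_i$ so that $\hat G_i+\operatorname{div}(q_i\hat B_i)$ is uniformly close to $\hat g_i$.

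Now keep $\hat u$, $\hat R$, $\hat\Phi$ and $q_i$ fixed, and replace the $\zeta_i$ by nearby rational vectors. The coefficients $\hat c_i$ change arbitrarily little in $C^1$. Each of the $n$ functions $\hat G_i+\operatorname{div}(q_i\hat B_i)$ remains close to $\dot E/n$, and Theorem 4.1 applies. ∎

## 6. The Large Deviations Principle

The nonlinear term in (1.1) conserves energy, so this finite-dimensional equation has a unique global strong solution. Put $Z^\varepsilon=(u^\varepsilon,u^\varepsilon\otimes u^\varepsilon)$.

**Theorem 6.1.** *Let $u_0\in\mathbb H$ and assume (1.2). The laws of $Z^\varepsilon$ satisfy the large deviations principle on $\mathcal X_T$, with speed $1/\varepsilon$ and with the good rate function $I$ defined in (2.1).*

We first reduce the theorem to two statements about controlled solutions. They are proved at the end of the section.

### 6.1. The controlled equation

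Extend $\mathcal B$ to $[-1,T]$ so that $\mathcal G=\mathcal B(0)-\mathcal B(-1)$. A *control* is a progressively measurable process $h$ with values in $\Pi_\Lambda\mathbb H$ whose cost $c(h)=\frac12\int_{-1}^T\|h\|^2dt$ is integrable.

Replace $\mathcal B$ by $\mathcal B+\varepsilon^{-1/2}\int h\,dt$. This adds $\int_{-1}^0h\,dt$ to the initial state in (1.1), and $\sqrt{2\nu}(-\Delta)^{1/2}h$ to the drift. Denote the resulting state by $Z^{\varepsilon,h}$.

**Statement 1.** *Suppose that $\varepsilon\to0$ along a sequence and that $c(h^\varepsilon)\le K$ almost surely. Then the pairs $(Z^{\varepsilon,h^\varepsilon},c(h^\varepsilon))$ are tight, and every limit in law $(Z,c)$ satisfies $I(Z)\le c$ almost surely.*

**Statement 2.** *Let $I(Z)<\infty$ and $\delta>0$. There are a point $\hat Z$ within distance $\delta$ of $Z$ and controls $h^\varepsilon$ such that $Z^{\varepsilon,h^\varepsilon}\to\hat Z$ in probability and $\limsup\mathbb E\,c(h^\varepsilon)\le I(Z)+\delta$.*

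### 6.2. Proof of the main result

*Proof of Theorem 6.1.* Let $\Psi$ be bounded and continuous on $\mathcal X_T$. By Theorem A.1,

$$
-\varepsilon\log\mathbb E\,e^{-\Psi(Z^\varepsilon)/\varepsilon}=\inf_h\mathbb E\big[c(h)+\Psi(Z^{\varepsilon,h})\big].\tag{6.1}
$$

By Statement 2, the upper limit of (6.1) is at most $\inf(I+\Psi)$.

Nearly optimal controls satisfy $\mathbb E\,c(h)\le2\sup|\Psi|+1$. Stopping them when the cost reaches $K$ increases the expectation in (6.1) by at most $C/K$. By Statement 1, the lower limit of (6.1) is therefore at least $\inf(I+\Psi)-C/K$. Let $K\to\infty$, and apply Lemma 2.1 and Theorem A.2. ∎

### 6.3. Proof of the auxiliary results

*Proof of Statement 1.* Let $u$ be the controlled solution and let $E=\frac12\|u\|^2$. The Itô formula gives

$$
E(t)=E(0)+\frac12\int_0^t\|h\|^2dt'-\int_0^t\Big\|\sqrt\nu(-\Delta)^{1/2}u-\frac h{\sqrt2}\Big\|^2dt'+\rho(t).\tag{6.2}
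$$

Here $\rho$ is the sum of a term $O(\varepsilon\nu\Lambda^5)$ and a martingale with quadratic variation $2\varepsilon\nu\int\|\nabla u\|^2$.

Taking expectations bounds $\mathbb E\,\nu\int\|\nabla u\|^2$. Hence $\sup|\rho|\to0$ in probability, and $\sup E$ is bounded in probability. The equation then shows that

$$
u(t)-u(0)+\int_0^t\Pi_\Lambda\operatorname{div}(u\otimes u)\,dt'\to0\quad\text{in }C([0,T];H^{-4})
$$

in probability. The integral is Lipschitz in $H^{-4}$, with constant $C\sup E$. Tightness in $\mathcal X_T$ follows by interpolation and the Arzelà–Ascoli theorem.

By the Skorokhod theorem we may assume that the states, the costs and all these error terms converge almost surely. The limit is a subsolution.

Since $\varepsilon\Lambda^3\to0$, we have $\frac12\|u(0)-u_0\|^2\le\frac12\int_{-1}^0\|h\|^2dt+o(1)$. For $\varphi$ as in the definition of $\mathcal V$, (6.2) gives

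$$
-\int_0^TE\varphi'\,dt\le E(0)+\frac12\int_0^T\|h\|^2dt+o(1).
$$

Combining the two inequalities, we get

$$
-\int_0^TE\varphi'\,dt-(u(0),u_0)+\tfrac12\|u_0\|^2\le c(h)+o(1).
$$

Pass to the limit, and take the supremum over $\varphi$. ∎

*Proof of Statement 2.* By Lemma 2.1 and Theorem 5.1, there are a strict subsolution $\hat Z$ near $Z$ and a family $v^\nu$ realising it, such that

$$
\limsup_{\nu\to0}\Big(\tfrac12\|v^\nu(0)-u_0\|^2+\mathcal A_\nu(v^\nu)\Big)\le I(Z)+\delta.
$$

The flows $v^\nu$ may be very unstable, so we use a feedback control. Let $z$ be the stationary process defined by

$$
dz=\nu\Delta z\,dt+\sqrt{2\nu\varepsilon}(-\Delta)^{1/2}d\mathcal B,\qquad z(0)=\sqrt\varepsilon\,\mathcal G,
$$

and put $\tilde u=\Pi_\Lambda v^\nu+z$. Take $h=\Pi_\Lambda(v^\nu(0)-u_0)$ on $[-1,0]$. On $[0,T]$ define $h$ by

$$
\sqrt{2\nu}(-\Delta)^{1/2}h=\Pi_\Lambda\mathcal N_\nu(v^\nu)+\Pi_\Lambda\operatorname{div}(\tilde u\otimes\tilde u-v^\nu\otimes v^\nu).
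$$

By uniqueness, $\tilde u$ is the controlled solution.

The vector $z(t,x)$ is Gaussian with variance at most $C\varepsilon\Lambda^3=o(\nu)$. Together with conditions 1 and 3 of Definition 2.3, this gives

$$
\mathbb E\int_0^T\|\tilde u\otimes\tilde u-v^\nu\otimes v^\nu\|^2dt=o(\nu).
$$

Hence $\mathbb E\,c(h)\le\frac12\|v^\nu(0)-u_0\|^2+\mathcal A_\nu(v^\nu)+o(1)$. Finally, $\sup_t\|z\|\to0$ in probability, by the argument used for (6.2). So the controlled state converges to $\hat Z$. ∎

## 7. Application to weak solutions and to steady flows

### 7.1. Weak solutions of the Euler equations

Let $u\in L^\infty(0,T;\mathbb H)$ be a weak solution of (1.3), taken weakly continuous in time, and let $E=\frac12\|u\|^2$. Monotonicity of $E$ is understood up to a null set of times.

**Proposition 7.1.** *With either the upper or the lower limit in $\varepsilon$,*

$$
\lim_{\delta\to0}\lim_{\varepsilon\to0}\varepsilon\log\mathbb P\big(\|u^\varepsilon-u\|_{L^2(0,T;\mathbb H)}<\delta\big)=-I(u,u\otimes u).
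$$

*The right side vanishes exactly when $u(0)=u_0$ and $E$ is non-increasing with $E\le\frac12\|u_0\|^2$.*

*Proof.* If $(v_n,v_n\otimes v_n)\to(u,u\otimes u)$ in $\mathcal X_T$, then $v_n\to u$ weakly in $L^2(0,T;\mathbb H)$ and the norms converge. So the convergence is strong. The event therefore contains the event that $Z^\varepsilon$ lies in a fixed neighbourhood of $(u,u\otimes u)$. This gives the lower bound.

The closures of the sets $\{(v,v\otimes v):\|v-u\|_{L^2(0,T;\mathbb H)}<\delta\}$ decrease to the point $(u,u\otimes u)$. Since $I$ is good, the upper bound follows. ∎

For the flat vortex sheet there are infinitely many solutions of zero cost [24]. On the exponential scale, thermal noise excludes none of them. We do not determine which of them are typical.

**Proposition 7.2.** *The energy of $u$ is non-increasing if and only if $u$ is the limit in $L^2(0,T;\mathbb H)$, as $\nu\to0$, of smooth solutions of*

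$$
\partial_tv^\nu+\mathcal P\operatorname{div}(v^\nu\otimes v^\nu)=\nu\Delta v^\nu+f^\nu,\qquad\|f^\nu\|_{L^2(0,T;\mathbb H^{-1})}=o(\sqrt\nu).
$$

*Proof.* If $E$ is non-increasing, use Lemma 2.1, Theorem 5.1 and a diagonal choice. The convergence is strong, as in the previous proof. The converse follows from $\frac d{dt}\frac12\|v^\nu\|^2\le\|f^\nu\|_*^2/(4\nu)$. ∎

For comparison, the inviscid approximations of Buckmaster and Vicol [8] are unforced, but they are weak solutions not known to be of Leray class. The forces of Bruè and De Lellis [6] are bounded in Hölder norms, but they do not vanish in the limit. Our forces are small only in the norm dual to the viscous dissipation.

### 7.2. Noise induced transitions and flow reversal

By the contraction principle, $u^\varepsilon(T)$ satisfies the large deviations principle in $\mathbb H^{-1}$, with rate function $I_T(u_1)=\inf\{I(u,Q):u(T)=u_1\}$.

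**Proposition 7.3.** *Let $u_0\ne0$ and $u_1$ be smooth steady solutions of (1.3) in $\mathbb H$. There is a constant $C=C(u_0,u_1)$ such that, for all $T>0$,*

$$
0\le I_T(u_1)-\tfrac12\big((\|u_1\|-\|u_0\|)^+\big)^2\le\frac CT.
$$

*In particular, the reversal from $u_0$ to $-u_0$ costs at most $C/T$.*

*Proof.* The first inequality follows from (2.2) and $2\mathcal V(Q)\ge\|u_1\|^2$.

For the second, let $v=\max(1,\|u_1\|/\|u_0\|)\,u_0$. Choose a smooth $S\ge0$ with $\operatorname{div}S=v-u_1$, and put

$$
u=\Big(1-\frac tT\Big)v+\frac tTu_1,\qquad Q=\Big(1-\frac tT\Big)v\otimes v+\frac tT\,u_1\otimes u_1+\frac ST.
$$

This is a subsolution with non-increasing energy. Its cost is $\frac12\|v-u_0\|^2+\frac1{2T}\int\operatorname{tr}S$. ∎

## Appendix A. The variational representation

**Theorem A.1** ([5]; see [9] for Hilbert spaces). *Let $\mathcal B$ be a standard finite-dimensional Wiener process on a bounded time interval, and let $\Psi$ be a bounded Borel function of its path. Then*

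$$
-\log\mathbb E\,e^{-\Psi(\mathcal B)}=\inf_h\mathbb E\Big[\frac12\int|h|^2dt+\Psi\Big(\mathcal B+\int^{\,\cdot}h\,dt\Big)\Big],
$$

*where $h$ ranges over the progressively measurable square-integrable processes.*

**Theorem A.2** ([13, Theorem 1.2.3]). *Let $Z^\varepsilon$ be random elements of a Polish space, and let $I\ge0$ have compact level sets. Suppose that $-\varepsilon\log\mathbb E\,e^{-\Psi(Z^\varepsilon)/\varepsilon}\to\inf(I+\Psi)$ for every bounded continuous $\Psi$. Then the laws of $Z^\varepsilon$ satisfy the large deviations principle with speed $1/\varepsilon$ and rate function $I$.*
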